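# Totally geodesic submanifolds in variable negative curvature: rigidity and flexibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed $C^\infty$ Riemannian manifold of negative curvature. We prove that if $M$ contains infinitely many maximal closed totally geodesic submanifolds of dimension greater than $\frac12\dim M$, then $M$ is locally symmetric and arithmetic. This was known for hypersurfaces of real-analytic metrics. We also show that the statement is false without a restriction on the dimension, even for analytic metrics. Thus the conjecture of Filip, Fisher and Lowe holds above the middle dimension and fails in general.

**Content.** In [Ze], Zeghib regards totally geodesic submanifolds as leaves of a tautological plane field. The union of these leaves is an analytic set when the metric is analytic, but a priori it may be fractal when the metric is only smooth. In §1 we study its invariant measures, in negative curvature and above the middle dimension. The result, Theorem 1.1, is a variable curvature counterpart of Ratner's measure theorem.

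In §2 we deduce the rigidity theorem (Theorem 2.2), compare it with earlier work, and state the counterexample (Theorem 2.4). Three longer proofs are postponed to §3.

## 1. The tautological plane field

Throughout, $M=\widetilde M/\Gamma$ is a closed connected $C^\infty$ manifold of negative sectional curvature and dimension $n\ge3$, with curvature tensor $R$.

A *geodesic submanifold* of $\widetilde M$ is a complete connected totally geodesic submanifold. If its stabilizer in $\Gamma$ acts cocompactly on it, the quotient is a *closed geodesic submanifold* of $M$, in general only immersed. Its lifts form a locally finite family, and inclusion means inclusion of suitable lifts. There are only countably many closed geodesic submanifolds of positive dimension, since a lift is determined by its finitely generated stabilizer.

**Leaves.** Let $\pi:Gr^d(M)\to M$ be the bundle of tangent $d$-planes. The tautological plane field $\tau$ assigns to $P$ its horizontal lift at the point $P$. Let $\mathcal D^d$ be the compact set of planes $P$ that lift to a tangent plane of a $d$-dimensional geodesic submanifold $L_P\subset\widetilde M$. It is a union of leaves of $\tau$. Flows of vector fields tangent to $\tau$ give smooth charts, called flow boxes, in which $\mathcal D^d$ is the product of a $d$-disc and a closed set.

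**Invariant measures.** The geodesic flow acts on pairs $(P,v)$, with $v\in P$ a unit vector, by parallel transport. A probability $\mu$ on $\mathcal D^d$ is *invariant* if this flow preserves the measure obtained by adding the round measure in $v$.

Applying this to the functions $\langle Y,v\rangle$ gives $\int\operatorname{div}Y\,d\mu=0$ for vector fields $Y$ tangent to the leaves. So, equivalently, $\mu$ is locally the product of the leaf volume and a transverse measure. The normalized volume of a closed geodesic submanifold is an example. Invariance passes to weak limits and to ergodic components.

**Structure Theorem 1.1.** *Let $n/2<d\le n$, and let $\mu$ be an invariant measure on $\mathcal D^d$. Then $\mu$-almost every plane is tangent to a closed geodesic submanifold which either has dimension $d$ or is locally symmetric.*

Leaves have bounded geometry, so a leaf of positive mass, having finite volume, is closed. Until the proof of the theorem, we therefore assume that $n/2<d<n$, and that $\mu$ is ergodic and gives no mass to any leaf. Let $Z$ be its support.

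**Tangent spaces of $Z$.** For $P\in Z$, let $\mathcal T_P$ be the common kernel at $P$ of the differentials of the smooth functions vanishing on $Z$. It contains $\tau(P)$. Let $Z^\circ$ be the set where $\dim\mathcal T_P$ is minimal. A function is *flat* at a point if its Taylor series there is zero.

**Lemma 1.2.** *The set $Z^\circ$ is open in $Z$ and has full measure. Near a point of $Z^\circ$, the set $Z$ lies in a submanifold $W$, of dimension greater than $d$, with $TW=\mathcal T$ along $Z$. A smooth function on $W$ which vanishes on $Z$ is flat along $Z$.*

*Proof.* The dimension of $\mathcal T_P$ is upper semicontinuous and constant on leaves. This gives the first assertion.

Choose functions vanishing on $Z$ whose differentials at $P$ are independent and cut out $\mathcal T_P$. Let $W$ be their zero set. Then $\mathcal T\subset TW$ near $P$, with equality by minimality. If $\dim W=d$, then $Z$ is locally a single plaque, which has positive mass. Finally, a function on $W$ vanishing on $Z$ has first derivatives vanishing on $Z$, and we iterate. ♦

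**Jacobi fields along the leaves.** Put $\nu_P=P^\perp$. The normal bundle of $\tau$ is $J=\nu\oplus\operatorname{Hom}(P,\nu)$. Linearizing parallel transport shows that flows tangent to $\tau$ move $(V,A)\in J$ along a leaf according to
$$\nabla_vV=Av,\qquad (\nabla_vA)u=(R(v,V)u)^\perp.\tag{1}$$

In a flow box, this transport is trivial on $E=\mathcal T/\tau$, a nonzero continuous bundle over $Z^\circ$. Hence $E_P$ is a space of normal fields $V$ defined on all of $L_P$, with $A=\nabla V$. Each of them is a Jacobi field along every geodesic of $L_P$.

**Lemma 1.3.** *There is a nonzero continuous subbundle $\nu'\subset\nu$ over $Z^\circ$, parallel along the leaves, such that $(V,A)\mapsto(V,Av)$ maps $E_P$ onto $\nu'_P\oplus\nu'_P$ for every nonzero $v\in P$.*

*Proof.* Over the geodesic flow, the subbundle $J^0=\{V=0,\ Av=0\}$ is transported isometrically. The quotient $J/J^0$ is the space of Jacobi fields with values in $\nu$, on which the flow is uniformly hyperbolic. Integrating the second equation of (1) from $\pm\infty$ gives a continuous invariant splitting $J=J^s\oplus J^0\oplus J^u$, with $J^s$ contracted and $J^u$ expanded.

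Under the flow, any subspace of $J$ approaches the set of subspaces which are the sum of their intersections with these three bundles. Hence $E=E^s\oplus E^0\oplus E^u$ at recurrent pairs $(P,v)$. By density, this holds at all pairs over $Z^\circ$.

The three ranks are locally constant. They are constant because $d\ge2$ and $\mu$ is ergodic. Reversing $v$ shows that $E^s$ and $E^u$ have the same rank $k$. We have $k\ge1$, since otherwise every $V$ vanishes identically.

Fix a leaf $L$ and a point $x\in L$. For $\xi\in\partial_\infty L$, let $B(\xi)$ consist of the fields in $E$ whose 1-jet is bounded along rays ending at $\xi$. By (1), the choice of ray is immaterial, and $B(\xi)=E^s\oplus E^0$ along any such ray. Using the geodesic joining two points $\xi\ne\xi'$, we get
$$B(\xi)+B(\xi')=E.\tag{2}$$

Let $\nu'_x$ be the space of values at $x$ of the fields in $E$. The values of $B(\xi)$ form a $k$-dimensional subspace of $\nu'_x$, continuous in $\xi$. Suppose that it is proper. Locally in $\xi$, choose a continuous unit vector $w(\xi)\in\nu'_x$ orthogonal to it. By (2), $w$ is injective. It maps an open subset of $S^{d-1}$ to $S^{n-d-1}$, contradicting invariance of domain.

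So $\nu'$ has rank $k$. Along a geodesic with velocity $v$, the quotient $E/E^0$ is a $2k$-dimensional space of Jacobi fields with values in $\nu'$. Those vanishing at $t=0$ can be written $V(t)=t\,w(t)$, with $w$ a section of $\nu'$, and the vectors $w(0)$ fill $\nu'_x$. Since $2w'(0)=V''(0)=0$, the bundle $\nu'$ is parallel. Surjectivity now follows by counting dimensions. ♦

**Symmetry of the leaves.** The next lemma uses a foliated form of an argument of Eberlein [Eb].

**Lemma 1.4.** *Almost every $L_P$ is a symmetric space.*

*Proof.* For $V_1,V_2\in E_P$, the Wronskian $\langle\nabla_vV_1,V_2\rangle-\langle V_1,\nabla_vV_2\rangle$ is constant along geodesics. It is therefore dual to a Killing field of $L=L_P$. By Lemma 1.3, some Wronskian is nonzero. So the identity component $I$ of $\operatorname{Isom}(L)$ is nontrivial.

On a set of leaves of positive measure, one cannot make a measurable choice, depending only on the leaf, of either of the following objects.

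* *A proper nonempty closed convex subset of $L$.* The distance to it is convex along geodesics. By Poincaré recurrence it is constant along almost every geodesic, hence constant.
* *A proper nonempty closed subset of $\partial_\infty L$.* The angle between $v$ and this set tends to $\pi$ along each geodesic not ending in it. By recurrence, the angle takes only the values $0$ and $\pi$. This is impossible on a connected sphere.

An abelian group of isometries either has a fixed point in $L$, or has a limit set of one or two points. It follows that $I$ has no nontrivial canonical abelian normal subgroup, so $I$ is semisimple with trivial centre. It also follows that $I$ has no fixed point in $L\cup\partial_\infty L$, and that its limit set is $\partial_\infty L$.

Write $I=KAN$. The group $K$ fixes some $x\in L$, and $AN$ fixes some $\xi\in\partial_\infty L$. The closed invariant set $I\xi=K\xi$ has more than one point, so it contains the limit set. Thus $K$ is transitive on the unit sphere at $x$. Since $I$ moves $x$, the orbit of $x$ is open, and hence is all of $L$. So $L$ is two-point homogeneous, and therefore symmetric. ♦

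Put $T_P=P\oplus\nu'_P=d\pi(\mathcal T_P)$.

**Lemma 1.5.** *We have $(\nabla_vR)(w,v)v=0$ for $P\in Z^\circ$, $v\in P$ and $w\in T_P$.*

*Proof.* By continuity, we may assume that $L_P$ is symmetric. This settles the case $w\in P$.

Let $\mathcal A=\{A:(0,A)\in E_P\}$, and let $v\neq0$. We claim that the images of those $A\in\mathcal A$ with $Av=0$ span $\nu'_P$. Suppose that $w\in\nu'_P$ is orthogonal to all of them. Then $A\mapsto A^*w$ factors through $A\mapsto Av$, so its image has dimension at most $k<d$. Some nonzero $u\in P$ therefore satisfies $\langle Au,w\rangle=0$ for all $A\in\mathcal A$. By Lemma 1.3, $w=0$.

Take $A\in\mathcal A$ with $Av=0$. The corresponding field $V$ vanishes on the geodesic $\gamma$ directed by $v$, and $A=\nabla V$ is parallel along $\gamma$. Differentiating the restriction of $V$ to a variation of $\gamma$ through geodesics of $L_P$ shows that $A$ sends Jacobi fields of $L_P$ to Jacobi fields of $M$.

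Since $L_P$ is symmetric, the normal space of $\gamma$ in $L_P$ has a basis of parallel fields $u(t)$ such that $e^{\kappa t}u(t)$ is Jacobi for some constant $\kappa$. So $Au(t)$, if nonzero, is a parallel eigenvector of $R(\cdot,\dot\gamma)\dot\gamma$ with constant eigenvalue $-\kappa^2$. These vectors span $\nu'$, which proves the lemma. ♦

**Osculating frames.** Let $X=G/K$ be a negatively curved symmetric space, with $G=\operatorname{Isom}_0(X)$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $R_0$ be the curvature tensor on $\mathfrak p$. Let $\mathcal F$ be the compact manifold of isometric linear maps $f:\mathfrak p\to T_xM$, $x\in M$.

Each $\xi\in\mathfrak g$ defines a vector field $\xi^*$ on $\mathcal F$, depending linearly on $\xi$. The algebra $\mathfrak k$ acts by precomposition, and $e\in\mathfrak p$ acts by parallel transport along the geodesic directed by $f(e)$. We write $f\cdot\exp\xi$ for the time-one map.

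Call $f$ *osculating* if
$$f\cdot\exp\xi\cdot\exp\eta\qquad\text{and}\qquad f\cdot\exp\big(\log(e^\xi e^\eta)\big)$$
have the same Taylor series at $\xi=\eta=0$. This is a closed condition on $f$. It implies $[\xi^*,\eta^*]=[\xi,\eta]^*$ at $f$.

**Osculation Theorem 1.6** (see §3.1)**.** *There are such a space $X$ and a Lie triple system $\mathfrak p_0\subset\mathfrak p$ for which $(T_P,P,R)$ is isometrically isomorphic to $(\mathfrak p,\mathfrak p_0,R_0)$ for all $P\in Z^\circ$. The set $\Omega\subset\mathcal F$ of these isomorphisms has the following properties.*

(a) *It is invariant under parallel transport along the leaves.*

(b) *It consists of osculating frames.*

(c) *Fix $f\in\Omega$. As $f'\to f$ in $\Omega$, the distance from $f'$ to the local submanifold $f\cdot\exp\mathfrak g$ is $O(\operatorname{dist}(f,f')^\infty)$.*

Let $\mathfrak h=\mathfrak p_0+[\mathfrak p_0,\mathfrak p_0]$. This is a noncompact simple Lie algebra. Let $H$ be the corresponding simply connected group. By (a) and (b), $H$ acts on $\Omega$ on the right.

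The set $\Omega$ is a principal bundle over $Z^\circ$ with compact structure group. Lift $\mu$ using Haar measure on the fibres. Over each leaf, the standard horizontal fields preserve the product of volume and Haar measure. So the lift is $H$-invariant.

Its ergodic components project to invariant measures, and almost all of them project to $\mu$, since $\mu$ is ergodic. Fix one such component $\lambda$.

**Invariance Theorem 1.7** (see §3.2)**.** *The measure $\lambda$ is preserved by the flow of some $\eta\in\mathfrak g$ which does not normalize $\mathfrak h$.*

*Proof of Theorem 1.1.* We use descending induction on $d$, the case $d=n$ being trivial. We may assume that $\mu$ is as above.

The elements $\xi\in\mathfrak g$ preserving $\lambda$ are those with $\int\xi^*\varphi\,d\lambda=0$ for all smooth $\varphi$. They form a subalgebra $\mathfrak g_1$, since the support of $\lambda$ consists of osculating frames.

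As $H$ fixes no point at infinity of $X$, the radical of $\mathfrak g_1$ has a fixed point in $X$. A Levi factor containing $\mathfrak h$ has a single noncompact simple ideal, because $X$ has rank one. By the Karpelevich–Mostow theorem, this ideal has a totally geodesic orbit $X_1$, which contains $X_0=\exp\mathfrak p_0$. The fixed sets of the radical and of the compact ideals are invariant under it, so they contain $X_1$. Thus $\mathfrak g_1$ preserves $X_1$. By Theorem 1.7, $X_1\ne X_0$.

Consequently $\mathfrak g_1$ contains a Lie triple system $\mathfrak p_1\supsetneq\mathfrak p_0$, of dimension $d_1>d$. The orbits of $\mathfrak p_1+[\mathfrak p_1,\mathfrak p_1]$ in the support of $\lambda$ project to totally geodesic isometric immersions $X_1\to M$. The image of $\lambda$ under $f\mapsto f(\mathfrak p_1)$ is therefore a measure on $\mathcal D^{d_1}$ with symmetric leaves. It is invariant, because $[\mathfrak p_1,\mathfrak p_1]$ acts transitively on the unit sphere of $\mathfrak p_1$.

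By induction, almost every $f(\mathfrak p_1)$ is tangent to a closed locally symmetric geodesic submanifold. So is $f(\mathfrak p_0)$. ♦

## 2. Closed geodesic submanifolds

**Absence of concentration.** To apply Theorem 1.1 to a limit of closed leaves, we need the following substitute for the theorem of Mozes and Shah [MS].

**Lemma 2.1.** *Let $N_i$ be closed geodesic submanifolds of dimension $d\ge2$ whose normalized volumes $\mu_i$ converge to $\mu$. Let $N$ be a closed geodesic submanifold containing no $N_i$. Then the set of planes tangent to $N$ is $\mu$-null.*

*Proof.* Let $\widetilde N_\alpha$ be the lifts of $N$. Let $O_t$ be the open set of planes having a lift whose closed $t$-ball is sent by $\exp$ into the open 1-neighbourhood of some $\widetilde N_\alpha$. It contains all planes tangent to $N$. It suffices to show that $\mu_i(O_t)\le Ce^{-ct}$, with constants independent of $i$.

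Write $N_i=L/\Lambda$. Let $U_\alpha\subset L$ be the set of points at distance less than 1 from $\widetilde N_\alpha$, and let $\Lambda_\alpha$ be the stabilizer of $\widetilde N_\alpha$ in $\Lambda$. A point belongs to a bounded number of the $U_\alpha$. Summing over $\alpha$ modulo $\Lambda$, we get
$$\sum\operatorname{vol}(U_\alpha/\Lambda_\alpha)\le C\operatorname{vol}(N_i).$$

If $\Lambda_\alpha\neq1$, the axes of its elements lie in $L\cap\widetilde N_\alpha$, a proper geodesic submanifold of $L$. Let $r$ be the distance in $L$ to this submanifold, or to any point if $\Lambda_\alpha=1$. Put $Y=\nabla\sqrt{1+r^2}$, so that $|Y|\le1$. If the curvature is at most $-a^2$, comparison and $d\ge2$ give
$$\operatorname{div}Y\ \ge\ (1+r^2)^{-3/2}+r(1+r^2)^{-1/2}a\tanh(ar)\ \ge\ c>0.$$

The time-$t$ flow of $Y$ on $L/\Lambda_\alpha$ thus expands volume by at least $e^{ct}$. It sends $\{x:\overline B_L(x,t)\subset U_\alpha\}/\Lambda_\alpha$ into $U_\alpha/\Lambda_\alpha$. Summing over $\alpha$ gives the required bound. ♦

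**Rigidity.** A proper closed geodesic submanifold of dimension at least 2 is *maximal* if it lies in no larger proper one.

**Finiteness Theorem 2.2.** *Let $M$ be a closed $C^\infty$ Riemannian manifold of negative curvature. If $M$ contains infinitely many maximal closed geodesic submanifolds of dimension greater than $\frac12\dim M$, then $M$ is locally symmetric and $\pi_1M$ is an arithmetic lattice.*

*Proof.* Take distinct maximal submanifolds $N_i$ of the same dimension $d>n/2$ whose normalized volumes converge to $\mu$. By Theorem 1.1 and countability, $\mu$ gives positive mass to the planes tangent to some closed geodesic submanifold $N$ which is $d$-dimensional or locally symmetric.

By Lemma 2.1, $N$ contains all but finitely many $N_i$. So $\dim N>d$, and $N$ is locally symmetric. Maximality gives $N=M$.

A closed real or complex hyperbolic manifold with infinitely many maximal closed geodesic submanifolds is arithmetic [BFMS1, BFMS2]. In the other rank one geometries, all lattices are arithmetic [Co, GS]. ♦

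Hypersurfaces are automatically maximal. Among negatively curved symmetric spaces, only those of constant curvature contain geodesic hypersurfaces.

**Corollary 2.3.** *A closed $C^\infty$ negatively curved manifold of dimension at least 3 with infinitely many closed totally geodesic hypersurfaces has constant curvature and is arithmetic.*

### 2.1 Some comments

**Earlier work.** For locally symmetric metrics, the arithmeticity theorems used above are due to Bader, Fisher, Miller and Stover. See also Margulis–Mohammadi [MM] and Baldi–Ullmo [BU].

In variable curvature, the closest work is that of Filip, Fisher and Lowe [FFL]. They proved Corollary 2.3 for real-analytic metrics. They conjectured that any closed negatively curved manifold with infinitely many maximal closed geodesic submanifolds is locally symmetric and arithmetic. Corollary 2.3 proves this conjecture in dimension 3.

Lemma 1.2 follows the principle of [Ze] that smooth data behave like analytic data on a suitable open set. Killing fields are obtained from Wronskians in [HPW], for an equation corresponding to codimension one. The proof of Theorem 1.7 adapts Ratner's polynomial divergence argument [Ra], in the form given by Einsiedler [Ei], to a space which is homogeneous only to infinite order along a closed set.

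**Example.** Some hypothesis on the dimension is needed in Theorem 2.2.

**Flexibility Theorem 2.4** (see §3.3)**.** *There is a closed real-analytic Riemannian manifold of negative curvature which is not locally symmetric and contains infinitely many maximal closed geodesic submanifolds.*

The construction uses the fact that two complex geodesics of a complex hyperbolic surface never share a real geodesic. In high codimension, they can all be pulled apart while remaining totally geodesic.

**The remaining range.** The example has large dimension. We do not determine for which pairs $(d,n)$ with $2\le d\le n/2$ rigidity holds.

## 3. Proofs

### 3.1 Proof of Theorem 1.6

Fix $P\in Z^\circ$. Put $x=\pi(P)$ and $m=\dim T_P$, and take $W$ from Lemma 1.2.

**The projection of $W$.** The differential of $\pi|_W$ has rank $m$ along $Z$. By Lemma 1.2, its minors of size $m+1$ are flat at $P$.

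Choose an $m$-dimensional submanifold $W_0\subset W$ through $P$ on which $\pi$ is an embedding, and put $M_0=\pi(W_0)$. Take coordinates $(x',x'')$ on $M$ with $M_0=\{x''=0\}$, and coordinates $(x'\circ\pi,y)$ on $W$ with $W_0=\{y=0\}$.

The function $x''\circ\pi$ vanishes on $W_0$, and its $y$-derivatives are among the above minors. So it is flat at $P$. Hence $\pi|_W$ agrees, up to a flat error, with a submersion $W\to M_0$.

**The Taylor series of $M_0$.** Let $\widehat W=\{(P',v'):P'\in W,\ v'\in P'\}$ and $p(P',v')=v'$. Fix a nonzero $v\in P$.

The generator of the geodesic flow on pairs is tangent to $\widehat W$ over $Z$. By Lemma 1.2, it is tangent up to a flat error. Differentiating $x''\circ\pi$ once and twice along it, we find that
$$dx''(v')\qquad\text{and}\qquad \operatorname{Hess}x''(v',v')$$
are flat on $\widehat W$ at $(P,v)$.

The first statement says that $p$ agrees, up to a flat error, with a map $p_0:\widehat W\to TM_0$. By Lemma 1.3, the image of $dp$ at $(P,v)$ is $T_P\oplus T_P$. So $p_0$ is a submersion.

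The second statement then says that $v'\mapsto\mathrm{II}(v',v')$ is flat at $v\in TM_0$, where $\mathrm{II}$ is the second fundamental form of $M_0$. This function is polynomial on the fibres. Therefore the tensor $\mathrm{II}$ is flat at $x$.

Similarly, let $Y$ be any vector field on $W$. By Lemmas 1.5 and 1.2, the function $(\nabla_{v'}R)(d\pi Y,v')v'$ is flat at $(P,v)$. By the same submersion argument, the tensor $(\nabla_{v'}R)(w,v')v'$ on $M_0$ is flat at $x$. This tensor determines $\nabla R$ linearly, through the Bianchi identities. So the covariant derivative of the curvature of $M_0$ is flat at $x$.

It follows that $R$ restricts on $T_P$ to the curvature tensor $R_0$ of a negatively curved symmetric space $X$. Normal coordinates give a local embedding $\psi:X\to M$, with image $M_0$, which is isometric and totally geodesic up to flat errors at the origin.

**The three properties.** The bundle $T$ is parallel along leaves, and $\nabla R$ vanishes on it. So the triple $(T_P,P,R)$ is parallel along leaves. Its isomorphism class is continuous in $P$, hence constant by ergodicity. This proves the first assertion and (a).

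Given $f\in\Omega$ over $P$, normalize $\psi$ to have differential $f$ at the origin. After orthonormalization, $g\mapsto d\psi\circ dg|_{\mathfrak p}$ maps a neighbourhood of $1\in G$ into $\mathcal F$. Up to errors flat at $1$, it sends each left-invariant field $\xi$ to $\xi^*$. This proves (b). It also shows that this map has the same Taylor series as $e^\xi\mapsto f\cdot\exp\xi$.

Finally, let $f'\in\Omega$ lie over $P'$, at distance $\rho$ from $f$. The space $T_{P'}=d\pi(T_{P'}W)$ is within $O(\rho^\infty)$ of a tangent space of $M_0$. So, with the same error, $f'=d\psi\circ dg\circ b$, where $g\in G$ and $b\in O(\mathfrak p)$ are near the identity and $b^*R_0=R_0+O(\rho^\infty)$.

The orbit map of $O(\mathfrak p)/\operatorname{Aut}(R_0)$ is an embedding, and $K$ is the identity component of $\operatorname{Aut}(R_0)$. Thus $b$ is within $O(\rho^\infty)$ of $K$. This proves (c). ♦

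### 3.2 Proof of Theorem 1.7

Let $\mathfrak z\subset\mathfrak k$ be the centralizer of $\mathfrak h$. Its flows preserve $\Omega$ and commute with $H$. The normalizer of $\mathfrak h$ is $\mathfrak h\oplus\mathfrak z$. Choose an $H$-invariant complement $\mathfrak q$ to it.

In a copy of $\mathfrak{sl}_2(\mathbf R)$ in $\mathfrak h$, choose $a$ and $u\neq0$ with $[a,u]=u$. Put $u_t=\exp tu$. By the Mautner phenomenon [Mo], $u_t$ is ergodic for $\lambda$.

**One step.** For $f\in\Omega$, $|\xi|\le1$ and bounded $\eta\in\mathfrak h$, we have, for every $N$,
$$\operatorname{dist}\big(f\cdot\exp\xi\cdot\exp\eta,\ \ f\cdot\exp\eta\cdot\exp(\operatorname{Ad}(e^{-\eta})\xi)\big)\le C_N|\xi|^N.\tag{3}$$

Indeed, put $F(t,\xi)=f\cdot\exp t\eta\cdot\exp(\operatorname{Ad}(e^{-t\eta})\xi)$. Since $f\cdot\exp t\eta$ is osculating, $\partial_tF-\eta^*(F)$ is flat at $\xi=0$. Its derivatives are uniformly bounded, by compactness of $\mathcal F$. Gronwall's inequality gives (3).

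**Pairs of generic points.** By Birkhoff's and Egorov's theorems, there is $Q_0\subset\Omega$ with $\lambda(Q_0)>0.99$ on which the $u_t$-averages of each continuous function converge uniformly.

Fix a small ball $\mathcal B\subset H$ about the identity, with normalized Haar measure. Let $Q_1$ be the set of $f$ such that $fh\in Q_0$ for a set of $h\in\mathcal B$ of measure greater than $0.9$. By Fubini's theorem, $\lambda(Q_1)>0$.

Since leaves are $\mu$-null, there are $f\in Q_1$ and a sequence $f_j\to f$ in $Q_1$, none of whose terms lies over the leaf of $f$. Choose a transversal $\Sigma$ to the local $(\mathfrak h\oplus\mathfrak z)$-orbit of $f$ which contains $f\cdot\exp\mathfrak q$ locally. Write
$$f_j=\sigma_jh_jk_j,\qquad \sigma_j\in(\Sigma\cap\Omega)\setminus\{f\},$$
with $h_j\to1$ in $H$ and $k_j\to1$ in $\exp\mathfrak z$.

The submanifold $f\cdot\exp\mathfrak g$ meets $\Sigma$ transversally along $f\cdot\exp\mathfrak q$. By Theorem 1.6(c), $\sigma_j$ is within $O(|\zeta_j|^\infty)$ of $f\cdot\exp\zeta_j$, for some nonzero $\zeta_j\to0$ in $\mathfrak q$.

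For a unit vector $\zeta\in\mathfrak q$, the analytic function $h\mapsto[u,\operatorname{Ad}(h^{-1})\zeta]$ is not zero, because the conjugates of $u$ span $\mathfrak h$. By compactness, there is $c>0$, independent of $\zeta$, such that its norm is at least $c$ on half of $\mathcal B$.

For large $j$, we can therefore choose $h\in\mathcal B$ for which this bound holds for $\zeta_j/|\zeta_j|$, and for which $fh$ and $f_jh_j^{-1}h$ both lie in $Q_0$. Put $z_j=fh$, $z'_j=\sigma_jh$ and $\xi_j=\operatorname{Ad}(h^{-1})\zeta_j$. Using (3), we obtain
$$z_j,\ z'_jk_j\in Q_0,\qquad \operatorname{dist}(z'_j,\ z_j\cdot\exp\xi_j)=O(|\xi_j|^\infty),\qquad |[u,\xi_j]|\ge c|\xi_j|.$$

**Polynomial divergence.** Fix a small $\delta>0$. Consider the $\mathfrak q$-valued polynomial $p_j(t)=\operatorname{Ad}(u_{-t})\xi_j$. Let $T_j$ be the first positive time at which $|p_j|=\delta$. Markov's inequality and the bound on the degree give
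$$c_\delta|\xi_j|^{-1/\dim\mathfrak g}\le T_j\le C|\xi_j|^{-1}.$$

We claim that, uniformly for $T_j/2\le t\le T_j$,
$$\operatorname{dist}\big(z'_ju_t,\ z_ju_t\cdot\exp p_j(t)\big)\le C\delta^2+o(1)\qquad(j\to\infty),\tag{4}$$
with $C$ independent of $\delta$.

Write $u_t=e^{sa}u_1e^{-sa}$, with $s=\log t$. Divide this product into $O(\log(1/|\xi_j|))$ steps of length at most one. At each step, the displacement is transformed by the adjoint action. The existing error is multiplied by at most a constant $D$, and (3) adds a new error.

Let $\xi'=\operatorname{Ad}(e^{-sa})\xi_j$ be the displacement after the first factor. For $0\le\theta\le1$, the vector
$$\operatorname{Ad}(e^{sa})\operatorname{Ad}(u_{-\theta})\xi'=p_j(\theta t)$$
has norm at most $\delta$.

In a nontrivial irreducible $\mathfrak{sl}_2$-summand, the highest weight of $a$ is at least $1/2$. The highest weight coordinate of $\operatorname{Ad}(u_{-\theta})\xi'$ is therefore $O(t^{-1/2})$. It is a polynomial in $\theta$ whose coefficients are nonzero multiples of all the coordinates of $\xi'$ in that summand. In the trivial summands, $\xi'$ equals $\xi_j$. Hence $|\xi'|\le|\xi_j|^b$ for a fixed $b\in(0,1)$ and large $j$.

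Weight coordinates vary monotonically under $e^{sa}$. So the displacement is $O(|\xi_j|^b)$ throughout the first two factors. In the third factor, $l$ steps before the end, it is $O(|\xi_j|^b+\delta e^{-l/2})$. The total error is at most
$$|\xi_j|^{-C}\big(O(|\xi_j|^\infty)+C_N|\xi_j|^{bN}\big)+C_N\sum_{l\ge0}D^l\big(\delta e^{-l/2}\big)^N.$$
Choosing $N$ large proves (4).

**Averaging.** Along a subsequence, $p_j(T_j)$ converges to some $\eta_\delta\in\mathfrak q$ of norm $\delta$. Let $\varphi$ be a smooth function on $\mathcal F$. Evaluate it at the two points in (4), and average over $(1-\theta)T_j\le t\le T_j$. On this interval, $p_j$ varies by $O(\theta)$.

Use $z_j,z'_jk_j\in Q_0$ and $k_j\to1$. Letting $j\to\infty$ and then $\theta\to0$, we get
$$\Big|\int\varphi(f\cdot\exp\eta_\delta)\,d\lambda(f)-\int\varphi\,d\lambda\Big|\le C_\varphi\delta^2.$$

Divide by $\delta$ and let $\delta\to0$. Any limit $\eta$ of $\eta_\delta/\delta$ is a unit vector of $\mathfrak q$ with $\int\eta^*\varphi\,d\lambda=0$ for all $\varphi$. Its flow preserves $\lambda$. ♦

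### 3.3 Proof of Theorem 2.4

**The initial manifold.** Take a Hermitian form $h_0\oplus h_1$ over a CM field of degree greater than 2. We require that $h_0$ have signature $(2,1)$ at one archimedean place and be positive at the others, and that $h_1$ be totally positive of large rank $l$.

A deep principal congruence subgroup gives a closed complex hyperbolic manifold $(M,g_M)$, of holomorphic curvature $-4$. The form $h_0$ gives a closed geodesic complex surface $B\subset M$. It is embedded, being a component of the fixed set of $\operatorname{diag}(1,-1)$. By density of rational vectors, the tangent lines of closed complex geodesics are dense in $\mathbf P(TB)$.

The integral unitary group of $h_1$ is finite. So, at a deep enough level, the normal bundle $\nu$ of $B$, with its connection, is $\mathcal L\otimes\mathbf C^l$ for a Hermitian line bundle $\mathcal L$.

Let $\mathcal E$ be the real rank 3 bundle of traceless Hermitian endomorphisms of $TB$, with its Levi-Civita connection $D$. By Narasimhan and Ramanan [NR], every Hermitian bundle with connection over $B$ embeds in a trivial bundle so that its connection is the projected one. The rank needed depends only on the original rank and on $\dim B$.

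Apply this to $\mathcal E_{\mathbf C}\otimes\mathcal L^{-1}$. For large $l$, we get an orthogonal splitting $\nu=\mathcal E\oplus\mathcal E'$ in which
$$\nabla(y,y')=(Dy-\beta^*y',\ D'y'+\beta y).$$
Here $\beta$ is a 1-form with values in $\operatorname{Hom}(\mathcal E,\mathcal E')$.

**A metric near $B$.** Identify a neighbourhood of $B$ with a neighbourhood of the zero section of $\nu$, using the exponential map. A tangent vector at $(y,y')$ has components $(v,Dy,D'y')$, with $v\in TB$. Put $r^2=|y|^2+|y'|^2$.

For a complex line $\ell\subset T_xB$, let $q(\ell)\in\mathcal E_x$ be the traceless part of the orthogonal projection onto $\ell$. The map $q$ identifies $\mathbf P(T_xB)$ with a round sphere in $\mathcal E_x$, and $|v|^2q(\mathbf Cv)$ is quadratic in $v$. So, for $C>0$ and small $\varepsilon\ge0$, the following formula defines a metric near $B$:
$$\begin{aligned}g_\varepsilon={}&(1+Cr^2)\big(|v|^2+|Dy|^2+|D'y'|^2\big)-2C\varepsilon|v|^2\langle y,q(\mathbf Cv)\rangle\\&+2\langle\beta_vy,D'y'\rangle-2\langle\beta_vDy,y'\rangle+2\langle(\nabla_v\beta)_vy,y'\rangle.\end{aligned}$$

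*For each geodesic $\gamma$ of $B$, its lift $y=\varepsilon q(\mathbf C\dot\gamma)$, $y'=0$ is a geodesic of $g_\varepsilon$.*

Indeed, the five quantities $Dy$, $y'$, $D'y'$, $\nabla_tv$ and $y-\varepsilon q(\mathbf Cv)$ vanish along this lift. A product of two of them does not contribute to the first variation of energy. Modulo such products, the Lagrangian of an arbitrary nearby curve is
$$(1-C\varepsilon^2|q|^2)\,|v|^2+2\frac{d}{dt}\langle\beta_vy,y'\rangle.$$
This follows by completing the square in $y$. Since $|q|$ is constant and $\gamma$ is a geodesic, the first variation vanishes.

For $\varepsilon>0$, the points $(\varepsilon q(\ell),0)$ form an embedded 5-manifold $S\cong\mathbf P(TB)$. It is foliated by the lifts of the complex geodesics of $B$. We have just shown that these leaves are totally geodesic. The closed ones are dense.

**Negative curvature.** The metrics $g_0$ and $g_M$ have the same 1-jet along $B$. So $B$ is totally geodesic for $g_0$, and planes tangent to $B$ keep their negative curvature.

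Up to $O(r^3)$, the parameter $C$ acts on $g_0$ through the conformal factor $1+Cr^2$. At a point of $B$, it therefore lowers the curvature of the plane with orthonormal basis $e_1,e_2$ by $C(|e_1^\perp|^2+|e_2^\perp|^2)$. Fix $C$ so large that all curvatures of $g_0$ along $B$ are negative, and those of planes normal to $B$ are less than $-17$.

We glue with a logarithmic cutoff, as in [BH]. For small $\rho$, take $\chi(r)$ equal to 1 for $r\le\rho^2$ and to 0 for $r\ge\rho$, with
$$r|\chi'|+r^2|\chi''|=O(1/|\log\rho|).$$
Since $g_0-g_M=O(r^2)$, the curvature tensor of $g_M+\chi(g_0-g_M)$ on $\{r\le\rho\}$ is within $o(1)$ of a convex combination of those of $g_M$ and $g_0$ along $B$. So this metric is negatively curved for small $\rho$.

Fix such a $\rho$. For sufficiently small $\varepsilon>0$, the metric $g=g_M+\chi(g_\varepsilon-g_M)$ is negatively curved and equals $g_\varepsilon$ near $S$. The leaves of $S$ have curvature close to $-4$. The planes tangent to the fibres of $S\to B$ have ambient curvature less than $-17$. Thus:

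$(*)$ *At every point of $S$, two planes tangent to $S$ have ambient curvatures whose ratio exceeds 4.*

**Analyticity.** The foliation and the induced metric on $\mathbf P(TB)$ are analytic, since they do not involve $\beta$. After a small diffeomorphism of $M$, we may assume that the embedding is analytic too. Choose an analytic tubular neighbourhood of $S$.

Among metrics inducing the given metric on $S$, the leaves are totally geodesic exactly when
$$\tfrac12(\partial g)(\dot c,\dot c)=\tfrac{d}{dt}\,g(\dot c,\partial)$$
for all leafwise geodesics $c$ and all normal coordinate fields $\partial$. This prescribes the normal derivatives of $g$ on the leaf planes, through an analytic differential operator, in terms of the mixed coefficients. The remaining components of the 1-jet along $S$ are free. Approximating the free components, we can make this 1-jet analytic while keeping the condition.

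By Cartan's Theorem B [Ca], this 1-jet extends to an analytic tensor $g_1$ on $M$. By Theorem A, we can write $g-g_1=\sum\varphi_iG_i$. The sum is finite, the $\varphi_i$ are smooth functions, and the $G_i$ are analytic tensors with zero 1-jet along $S$. Approximate the $\varphi_i$ by analytic functions. We obtain an analytic metric of negative curvature for which the leaves are totally geodesic and $(*)$ holds.

**Maximality.** Consider the geodesic submanifolds of $\widetilde M$ which have cocompact stabilizer and contain a nonempty open subset of a lift of $S$. The space $\widetilde M$ is one of them. Choose one, $\widetilde N$, of least dimension. Let $O$ be the open subset it contains, and let $N$ be its closed quotient.

The manifold $N$ is analytic and negatively curved, of dimension at least 5. By $(*)$ it is not quarter-pinched, so it is not locally symmetric.

Every lift of a closed leaf meeting $O$ lies in $\widetilde N$. It lies in only finitely many translates of $\widetilde N$, so it defines a closed geodesic surface of $N$. Each of these surfaces lies in a maximal closed geodesic submanifold of $N$.

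Suppose that $N$ had only finitely many maximal ones. Their lifts would form a locally finite family of closed sets covering a dense subset of $O$, hence all of $O$. One of them would contain a nonempty open subset of $O$, contradicting the choice of $\widetilde N$. ♦
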